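\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Degenerations to unions of linear spaces]{Degenerating projective varieties to unions of linear spaces via quasi-valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

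\begin{document}

\begin{abstract}
We prove that every reduced projective scheme over an algebraically closed field degenerates, in all sufficiently high Veronese embeddings, to a reduced union of linear spaces. The degeneration is isotrivial, preserves the Hilbert function, and is constructed from a sequence of quasi-valuations.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the question of which projective varieties can be broken into linear spaces. By an \emph{arrangement} we mean a finite union of linear subspaces of a projective space, with its reduced scheme structure. We ask for a flat family whose general fibre is a given variety and whose special fibre is an arrangement. Neither multiple nor embedded components are allowed.

The question goes back to Zeuthen, who asked whether space curves specialise to unions of lines with only nodes, and to Zappa, who studied degenerations of surfaces to unions of planes. If the embedding and the singularities of the limit are prescribed, there are obstructions. Hartshorne \cite{H97} answered Zeuthen's question in the negative, and Calabri, Ciliberto, Flamini and Miranda \cite{CCFM} found numerical restrictions on surfaces. Arrangements of coordinate subspaces, such as Hodge's degeneration of the Grassmann variety \cite{Ho,DEP}, also arise as Gr\"obner limits only under strong restrictions \cite{CDV}.

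There remains the existence problem, in which any arrangement is allowed and the variety may be re-embedded. An arithmetically Cohen--Macaulay variety degenerates to a cone over a finite set of points, by taking general hyperplane sections. This settles the case of curves. However, if $H^i(X,\cO_X)\neq0$ for some $0<i<\dim X$, then by semicontinuity no embedding of $X$ degenerates to such a cone. Special constructions exist for some varieties of this kind, for instance for abelian surfaces \cite{GP}.

We know of two general results. Hartshorne \cite{H66} connects any subscheme to an arrangement within the Hilbert scheme, but by a chain of specialisations and generalisations passing through non-reduced schemes. Chiriv\`i, Fang and Littelmann \cite{CFL} degenerate every projective variety which is smooth in codimension one to a reduced union of toric varieties, which need not be normal; see also Knutson's balanced normal cones \cite{Kn}. We solve the existence problem completely (Theorem \ref{Thm:main}):

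\medskip
\emph{Let $X$ be a reduced projective scheme over an algebraically closed field, and let $\cO_X(1)$ be very ample. For all $N\gg0$, the image of $X$ under $|\cO_X(N)|$ degenerates, through projectively equivalent copies of itself, to an arrangement with the same Hilbert function.}
\medskip

There is no assumption on the singularities of $X$, on its cohomology, or on the characteristic.

Let us describe the construction. Put $n=\dim X$. We choose $n$ general pencils on $X$, whose graph is finite over $(\PP^1)^n$. A first quasi-valuation, a variant of the deformation to the normal cone, measures vanishing along the base loci of the pencils and along a flag of linear sections. It splits the coordinate ring into spaces of sections on finitely many subschemes of this graph. Next we measure vanishing along one general member of each pencil, much as one does along a general flag in \cite{CFL}. The resulting algebra is built from finitely many $\NN^n$-graded algebras over a polynomial ring $K[z_1,\ldots,z_n]$.

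At this stage the components may still be tangent to each other. We remove the tangencies by measuring divisibility by the polynomials $1-z_i^k$ for large $k$. Replacing a power by a polynomial with distinct roots is Hartshorne's device \cite{H66}. Here it is used to specialise a scheme further, where Hartshorne used it to generalise one. Finally we keep only products taken along chains of lattice points, as in the passage from a Hodge algebra to its discrete algebra \cite{DEP}. Each chain has a largest element, and this is what makes the limit generated in degree one.

Section \ref{Sec:qv} recalls quasi-valuations and their relation to Gr\"obner degenerations. Section \ref{Sec:chains} treats chains of lattice points and gives a criterion for an algebra to degenerate to an arrangement. The pencils are studied in Section \ref{Sec:pencils}, and the quasi-valuations attached to them in Section \ref{Sec:three}. The theorem is proved in Section \ref{Sec:appl}, and Section \ref{Sec:outlook} lists some questions.

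\section{Quasi-valuations and Gr\"obner degenerations}\label{Sec:qv}

Throughout, $K$ is an algebraically closed field and $\NN=\{0,1,2,\ldots\}$. A \emph{graded algebra} is a commutative algebra $A=\bigoplus_{d\ge0}A_d$ with $A_0=K$ and $\dim A_d<\infty$. When describing such an algebra we only specify the degrees $d\geq1$. The symbol $\le$ denotes the componentwise order on $\ZZ^l$, and $\preceq$ denotes the lexicographic order.

We use quasi-valuations \cite{KM} in the form of filtrations.

\begin{definition}
A \emph{quasi-valuation} on $A$ is a family of subspaces $F^wA_d\subset A_d$, $w\in\ZZ^l$, decreasing with respect to $\preceq$, such that:
\begin{itemize}
\item[(a)] for $0\ne g\in A_d$ there is a largest $w=\nu(g)$ with $g\in F^wA_d$, and $\nu(1)=0$;
\item[(b)] $F^wA_d\cdot F^{w'}A_{d'}\subset F^{w+w'}A_{d+d'}$.
\end{itemize}
The associated graded algebra is $\gr A=\bigoplus_{d,w}F^wA_d/\sum_{w'\succ w}F^{w'}A_d$. We write $A\rightsquigarrow B$ if $B\cong\gr A$ for some quasi-valuation on $A$.
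\end{definition}

The algebras $A$ and $\gr A$ have the same Hilbert function. The next lemma is standard.

\begin{lemma}\label{Lem:groebner}
Suppose that $A\rightsquigarrow B$ and that $B$ is generated in degree one. Then $A$ is generated in degree one. Writing $A=\operatorname{Sym}(A_1)/I$, we have $B\cong\operatorname{Sym}(A_1)/\ini_\omega(I)$ for some integral weights $\omega$ on a basis of $A_1$.
\end{lemma}

\begin{proof}
Lift a homogeneous basis of $B_1$ to a basis of $A_1$. The monomials in these lifts span $A$, because their classes span $\gr A$. Give each basis element the weight $\nu$, and let $\ini_\nu$ denote the part of lowest weight. The ideal $\ini_\nu(I)$ lies in the kernel of $\operatorname{Sym}(A_1)\to B$, and equals it by comparison of Hilbert functions.

Choose finitely many homogeneous $g_j\in I$ whose initial forms generate $\ini_\nu(I)$. There is a linear map $\ZZ^l\to\ZZ$ preserving the strict order of the finitely many weights occurring in the $g_j$. Let $\omega$ be its composition with $\nu$. Then $\ini_\nu(I)\subset\ini_\omega(I)$, and the Hilbert functions again force equality.
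\end{proof}

\section{Chains of lattice points}\label{Sec:chains}

For $i=1,\ldots,l$ let $H_i(d;u_1,\ldots,u_{i-1})$ be a linear form with coefficients in $\NN$. Put
$$
P_d=\{u\in\NN^l\mid u_i\le H_i(d;u_1,\ldots,u_{i-1})\text{ for all }i\}.
$$
A \emph{decomposition} of $u\in P_d$ is a multiset of $d$ elements of $P_1$ with sum $u$. Given $\omega:P_1\to\ZZ^l$, the \emph{weight} of a decomposition is the sum of the values of $\omega$ on its elements.

The following is a form of the chimney triangulation of a Nakajima polytope \cite{DHZ,HPPS}. We give a proof because we need property (2).

\begin{proposition}\label{Prop:chains}
There is a map $\omega:P_1\to\ZZ^l$ such that for all $d\geq1$ and $u\in P_d$:
\begin{enumerate}
\item $u$ has a unique decomposition of $\preceq$-minimal weight, called \emph{standard};
\item the standard decomposition is a chain with respect to $\le$;
\item its $e$-fold repetition is the standard decomposition of $eu\in P_{ed}$.
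\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $l$, the case $l=0$ being trivial. Let $P'_d$ and $\omega'$ belong to the first $l-1$ coordinates. Choose a bijection $\tau:P'_1\to\{0,\ldots,Q-1\}$ such that $v<v'$ implies $\tau(v)>\tau(v')$, and set
$$
\omega(v,j)=\Big(\omega'(v),\ \sum_{t=0}^{j-1}\big(Qt+\tau(v)\big)\Big).
$$
Let $u=(u',j)\in P_d$, and let $v^1\le\cdots\le v^d$ be the standard decomposition of $u'$. Since $j\le\sum_iH_l(1;v^i)$, it lifts to a decomposition $\{(v^i,j_i)\}$ of $u$. Hence every decomposition of minimal weight is such a lift.

Consider the multiset of pairs $(v^i,t)$ with $0\le t<H_l(1;v^i)$, and give $(v,t)$ the cost $Qt+\tau(v)$. Distinct pairs have distinct costs. A lift is determined by the submultiset of the $j$ pairs $(v^i,t)$ with $t<j_i$, and the last coordinate of its weight is their total cost. The $j$ cheapest pairs do come from a lift, because the cost increases with $t$. This proves (1). The same description proves (3).

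If $v<v'$ both occur among the $v^i$ and a pair $(v,t)$ is selected, then $(v',t)$ is available, since $H_l(1;v)\le H_l(1;v')$, and it is strictly cheaper. So all copies of $(v',t)$ are selected. This proves (2).
\end{proof}

\begin{corollary}\label{Cor:criterion}
Let $G$ be a graded algebra with a finer algebra grading $G_d=\bigoplus_{u\in P_d}G_{d,u}$. Assume:
\begin{enumerate}
\item[(L1)] the dimensions of the spaces $G_{d,u}$ are bounded;
\item[(L2)] no $G_{d,u}$ contains a non-zero nilpotent element;
\item[(L3)] $G_{d,u}\cdot G_{1,v}=G_{d+1,u+v}$ whenever $d\ge1$, $u\in P_d$, $v\in P_1$ and $v\le u$.
\end{enumerate}
Then $G\rightsquigarrow D$, where $D$ is the homogeneous coordinate ring of an arrangement.
\end{corollary}

\begin{proof}
Let $\varphi(d,u)$ be the weight of the standard decomposition of $u\in P_d$. This function is subadditive, so the spaces
$$
F^wG_d=\bigoplus_{-\varphi(d,u)\succeq w}G_{d,u}
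$$
define a quasi-valuation. The algebra $D=\gr G$ has the same homogeneous pieces as $G$. A product of homogeneous elements is the same as in $G$ if $\varphi$ is additive on their degrees, and is zero otherwise.

By Proposition \ref{Prop:chains}(3), homogeneous elements have the same powers in $D$ as in $G$. So $D$ is reduced by (L2). Let $v^1\le\cdots\le v^d$ be the standard decomposition of $u$. Applying (L3) repeatedly, starting from $v^d$, gives $G_{1,v^d}\cdots G_{1,v^1}=G_{d,u}$, and this identity persists in $D$. So $D$ is generated in degree one.

Let $\mathfrak p$ be a minimal prime of $D$. It is homogeneous for the finer grading. Suppose $(D/\mathfrak p)_{d,u}$ contained two linearly independent elements. Their quotient would be transcendental over $K$, so $\dim(D/\mathfrak p)_{ed,eu}\ge e+1$ for all $e$, contrary to (L1). Thus $D/\mathfrak p$ is generated by non-zero elements $\xi_v$ of degree $(1,v)$, with at most one for each $v\in P_1$.

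Every monomial in the $\xi_v$ is non-zero, so its multiset of indices is a standard decomposition. By uniqueness, distinct monomials have distinct degrees. Hence $D/\mathfrak p$ is a polynomial ring in the $\xi_v$, and $\mathfrak p$ defines a linear space.
\end{proof}

\section{General pencils}\label{Sec:pencils}

From now on $X\subset\PP(V)$ is a reduced closed subscheme of dimension $n\ge1$. Let $C=(\PP^1)^n$, with coordinates $(y_i:y_i')$ on the $i$-th factor.

\subsection{The graph}
Choose general forms $s_1,s_1',\ldots,s_n,s_n'$ of degree $n$ and general linear forms $x_0,\ldots,x_n$. Bertini's theorem on reducedness, valid in every characteristic \cite[\S3.4]{FOV}, gives:
\begin{itemize}
\item[(T)] every subset of these $3n+1$ forms cuts out a reduced subscheme of $X$, on which each of the remaining forms is a non-zero-divisor.
\end{itemize}
In particular, any $n+1$ of the forms have no common zero on $X$. Let $Z\subset X\times C$ be defined by the equations $s_iy_i'=s_i'y_i$, $i=1,\ldots,n$.

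\begin{lemma}\label{Lem:finite}
The projection $Z\to C$ is finite.
\end{lemma}

\begin{proof}
Let $g_1,\ldots,g_n$ be forms of degree $n$ with infinitely many common zeros on $X$. Take the first $i$ with $\dim X\cap V(g_1,\ldots,g_i)>n-i$. Then $g_i$ vanishes on a positive-dimensional component of $X\cap V(g_1,\ldots,g_{i-1})$, which imposes at least $n+1$ linear conditions on $g_i$. So such tuples form a set of codimension at least $n+1$. For each point of $C$, the tuple $(s_iy_i'-s_i'y_i)_i$ is a surjective linear function of $(s,s')$. Since $\dim C=n$, the fibres of $Z\to C$ are all finite for general $(s,s')$.
\end{proof}

Let $\cI_i\subset\cO_X(n)$ be generated by $s_i$ and $s_i'$. For $h\in\NN^n$ put $|h|=\sum_ih_i$ and
$$
\cI^h=\prod_i\cI_i^{h_i}\subset\cO_X(n|h|).
$$

By (T), those of our forms which vanish at a point $\xi\in X$ give a regular sequence in $\cO_{X,\xi}$. Therefore $\cO_{X,\xi}$ is flat over the polynomial ring in them, while the other forms are units. It follows that identities between sums, products and intersections of monomial ideals in $s,s',x$ hold on $X$ if they hold for independent variables. For the same reason
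\begin{equation}\label{Eq:rees}
\bigoplus_{h\in\NN^n}\cI^h=\cO_X[y,y']/(s_iy_i'-s_i'y_i\mid i=1,\ldots,n).
\end{equation}

\subsection{Strata}
A \emph{type} is a pair $\lambda=(J,p)$ with $J\subset\{1,\ldots,n\}$ and $0\le p\le n$. The types form a finite lattice, with join $(J\cup J',\max\{p,p'\})$. For a type $\lambda$ and $S\subset\{1,\ldots,n\}$ define the possibly empty schemes
\begin{align*}
Y_\lambda&=X\cap V(s_i,s_i'\mid i\in J)\cap V(x_0,\ldots,x_{p-1}),\\
Z_\lambda&=Z\cap(Y_\lambda\times C),\\
Z_{\lambda,S}&=Z_\lambda\cap V(y_i'\mid i\in S).
\end{align*}
The scheme $Z_\lambda$ is the product of $(\PP^1)^J$ with a scheme which is finite over the remaining factors of $C$.

\begin{lemma}\label{Lem:strata}
The scheme $Z_{\lambda,S}$ is reduced, and $y_i'$ is a non-zero-divisor on it for $i\notin S$. If $i\in J\setminus S$, then $Z_{\lambda,S}\cong Z_{\lambda,S\cup\{i\}}\times\PP^1$.
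\end{lemma}

\begin{proof}
The scheme $Y'=Y_\lambda\cap V(s_i'\mid i\in S)$ is reduced by (T). Up to a factor $(\PP^1)^{J\setminus S}$, the scheme $Z_{\lambda,S}$ is defined over $Y'$ by the equations $s_iy_i'=s_i'y_i$ with $i\notin J\cup S$. As in \eqref{Eq:rees}, these equations present a multi-Rees algebra on $Y'$. It is a subalgebra of a polynomial algebra over $\cO_{Y'}$, locally, and $y_i'$ becomes the non-zero-divisor $s_i'$ times a variable. The assertions follow.
\end{proof}

\subsection{Algebras of leading terms}
Let $C_i$ be the product of the last $n-i$ factors of $C$. Let $\pi_i:C_{i-1}\to C_i$ and $q_i:Z\to C_i$ be the projections. We define $\NN^i$-graded sheaves of algebras $\cM^{\lambda,i}$ on $C_i$ by
$$
\cM^{\lambda,0}=q_{0*}\cO_{Z_\lambda},\qquad
\cM^{\lambda,i}=\Big(\bigoplus_{t\ge0}\pi_{i*}\big(\cM^{\lambda,i-1}(t)\big)\Big)\Big/(y_i'),
$$
where the twist is taken in the $i$-th factor of $C$. The class of $y_i$ is denoted by $z_i$. Its degree is the unit vector $\mathbf e_i$.

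Before the $i$-th step we replace $s_i,s_i'$ by a general basis of the same pencil, and change $y_i,y_i'$ accordingly. This does not affect $\cI_i$, $Y_\lambda$, $Z_\lambda$ or the earlier steps. Condition (T) is retained, since it holds on an open set of choices containing the original one.

Since $C_n$ is a point, $M^\lambda:=\cM^{\lambda,n}$ is an $\NN^n$-graded $K[z_1,\ldots,z_n]$-algebra with finite-dimensional pieces. For $\lambda\le\lambda'$, restriction induces compatible homomorphisms $\cM^{\lambda,i}\to\cM^{\lambda',i}$.

\begin{proposition}\label{Prop:M}
There is an integer $\kappa\geq1$ such that for all types $\lambda=(J,p)$, all $i$ and all $a\in\NN^i$:
\begin{enumerate}
\item $\cM^{\lambda,i}_a$ is coherent and is pulled back from the product of the factors of $C_i$ with index outside $J$;
\item for $j\le i$, the map $z_j:\cM^{\lambda,i}_a\to\cM^{\lambda,i}_{a+\mathbf e_j}$ is an isomorphism if $j\in J$ or $a_j\ge\kappa$;
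\item there is an embedding of graded $K[z_1,\ldots,z_i]$-algebras
$$
\cM^{\lambda,i}\hookrightarrow\bigoplus_{a\in\NN^i}\big(q_{i*}\cO_{Z_{\lambda,\supp a}}\big)\,z^a,
$$
where functions on the right are multiplied on the intersection of their domains.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $i$, the case $i=0$ being clear. Let $\cG=\cM_a^{\lambda,i-1}$, viewed as a subsheaf of $\cH=q_{i-1*}\cO_{Z_{\lambda,\supp a}}$. By (2), only finitely many pairs $\cG\subset\cH$ occur. So we may assume that $y_i'$ is a non-zero-divisor on all the sheaves $\cH$ and $\cH/\cG$. We have
$$
\cM^{\lambda,i}_{(a,0)}=\pi_{i*}\cG\subset\pi_{i*}\cH.
$$
For $t\ge1$, left exactness of direct images gives inclusions
$$
\cM^{\lambda,i}_{(a,t)}=\pi_{i*}\cG(t)/y_i'\pi_{i*}\cG(t-1)\subset\cG/y_i'\cG\subset\cH/y_i'\cH\subset q_{i*}\cO_{Z_{\lambda,\supp(a,t)}}.
$$
Here $V(y_i')$ is identified with $C_i$, and the twist is trivialised by $y_i^t$. These maps are multiplicative, which proves (3).

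The first inclusion is an equality for $t\gg0$, by Serre vanishing. This proves (2) for $j=i$ and large $t$. If $i\in J$, then $\cG=\pi_i^*\cG_0$ and $\cM^{\lambda,i}_{(a,t)}=\cG_0z_i^t$, which proves (1) and the rest of (2) for $j=i$. If $i\notin J$, then (1) follows by flat base change. For $j<i$, statement (2) follows by functoriality.
\end{proof}

\begin{corollary}\label{Cor:vanishing}
After increasing $\kappa$, the following holds. Let $\lambda=(J,p)$, let $t\ge\kappa$, and let $h\in\NN^n$ satisfy $h_j=t$ for all $j\notin J$. Then:
\begin{enumerate}
\item $H^0(X,\cI^h\otimes\cO_{Y_\lambda})=H^0(Z_\lambda,\cO(h))$ and $H^1(X,\cI^h\otimes\cO_{Y_\lambda})=0$;
\item $H^1\big(C_i,\cM_a^{\lambda,i}(h_{i+1},\ldots,h_n)\big)=0$ for all $i$ and $a$.
\end{enumerate}
Here $\cO(h)$ is pulled back from $C$.
\end{corollary}

\begin{proof}
In both statements, an index $j\in J$ contributes at most a tensor factor $H^0(\PP^1,\cO(h_j))$. We may therefore discard these indices. The remaining twist is then the $t$-th power of an ample line bundle, by Lemma \ref{Lem:finite} in the case of $Z_\lambda$.

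By \eqref{Eq:rees}, for $t\gg0$ the sheaf $\cI^h\otimes\cO_{Y_\lambda}$ is the direct image of $\cO_{Z_\lambda}(h)$, and the higher direct images vanish. Serre vanishing now gives (1). It also gives (2), because by Proposition \ref{Prop:M}(2) only finitely many sheaves occur up to isomorphism.
\end{proof}

\section{Quasi-valuations attached to the pencils}\label{Sec:three}

Fix an integer $k\ge\kappa$ which is invertible in $K$, and any integer $N\ge n^2k$. Let $R$ be the graded algebra with $R_d=H^0(X,\cO_X(Nd))$ for $d\geq1$.

\subsection{Vanishing along the base loci}
Put
$$
\Gamma_d=\{(h,\alpha)\in\NN^n\times\NN^{n+1}\mid h_i\le kd\text{ for all }i,\ \ n|h|+|\alpha|=Nd\},
$$
where $\alpha=(\alpha_0,\ldots,\alpha_n)$. The type $\lambda(\gamma)=(J,p)$ of $\gamma=(h,\alpha)\in\Gamma_d$ is given by
$$
J=\{i\mid h_i<kd\},\qquad p=\max(\supp\alpha\cup\{0\}).
$$
The type of a sum is the join of the types. Hence
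$$
A^{(0)}_d=\bigoplus_{\gamma=(h,\alpha)\in\Gamma_d}H^0(Z_{\lambda(\gamma)},\cO(h))
$$
defines a graded algebra, in which sections are multiplied after restriction. Corollary \ref{Cor:vanishing} applies to $\lambda(\gamma)$ and $h$, with $t=kd$.

\begin{proposition}\label{Prop:first}
We have $R\rightsquigarrow A^{(0)}$.
\end{proposition}

\begin{proof}
For $\gamma=(h,\alpha)\in\Gamma_d$ let $\cF_\gamma=x^\alpha\cI^h\subset\cO_X(Nd)$. These sheaves generate $\cO_X(Nd)$, since the $x_j$ have no common zero. They satisfy $\cF_\gamma\cF_{\gamma'}=\cF_{\gamma+\gamma'}$. So the spaces
$$
F^wR_d=H^0\Big(X,\sum_{\gamma\in\Gamma_d,\ \gamma\succeq w}\cF_\gamma\Big)
$$
define a quasi-valuation.

Let $\lambda=\lambda(\gamma)=(J,p)$, and let $\mathfrak a$ be the ideal sheaf of $Y_\lambda$. We claim that
\begin{equation}\label{Eq:monomial}
\cF_\gamma\cap\sum_{\gamma'\in\Gamma_d,\ \gamma'\succ\gamma}\cF_{\gamma'}=\mathfrak a\,\cF_\gamma.
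\end{equation}
As noted before \eqref{Eq:rees}, it suffices to check this for independent variables $s,s',x$.

If $i\in J$, then $|\alpha|\ge n$. Raising $h_i$ by one and removing $n$ units from $\alpha$ gives some $\gamma'\succ\gamma$ with $(s_i,s_i')\cF_\gamma\subset\cF_{\gamma'}$. If $j<p$, moving one unit from $\alpha_p$ to $\alpha_j$ gives some $\gamma'\succ\gamma$ with $x_j\cF_\gamma\subset\cF_{\gamma'}$. This proves one inclusion.

Conversely, let a monomial lie in $\cF_\gamma\cap\cF_{\gamma'}$ with $\gamma'=(h',\alpha')\succ\gamma$. Consider the first coordinate in which $\gamma$ and $\gamma'$ differ. If it is $h_i'>h_i$, then $i\in J$, and the monomial lies in $(s_i,s_i')\cF_\gamma$. If it is $\alpha_j'>\alpha_j$, then $|\alpha'|=|\alpha|$ forces $j<p$, and the monomial lies in $x_j\cF_\gamma$. This proves \eqref{Eq:monomial}.

Since $x^\alpha$ is a non-zero-divisor, the successive quotients of our filtration of $\cO_X(Nd)$ are the sheaves $\cF_\gamma/\mathfrak a\cF_\gamma\cong\cI^h\otimes\cO_{Y_\lambda}$. These identifications respect products. Now apply Corollary \ref{Cor:vanishing}(1).
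\end{proof}

\subsection{Vanishing along general members}
For $r\in\NN^n$ put
$$
W^\lambda_r=\bigoplus_{0\le a\le r}M^\lambda_a\subset M^\lambda.
$$
Using the homomorphisms $M^\lambda\to M^{\lambda'}$, we obtain a graded algebra $A$ with
$$
A_d=\bigoplus_{\gamma=(h,\alpha)\in\Gamma_d}W_h^{\lambda(\gamma)}.
$$

\begin{proposition}\label{Prop:second}
There is a sequence $A^{(0)}\rightsquigarrow A^{(1)}\rightsquigarrow\cdots\rightsquigarrow A^{(n)}=A$.
\end{proposition}

\begin{proof}
Define
$$
A^{(i)}_d=\bigoplus_{\gamma=(h,\alpha)\in\Gamma_d}\ \bigoplus_{0\le a\le(h_1,\ldots,h_i)}H^0\big(C_i,\cM_a^{\lambda(\gamma),i}(h_{i+1},\ldots,h_n)\big).
$$
Filter each summand $H^0(C_{i-1},\cG(h_i,\ldots,h_n))$ of $A^{(i-1)}$, where $\cG=\cM_a^{\lambda,i-1}$, by
$$
F^m=(y_i')^m\,H^0\big(C_{i-1},\cG(h_i-m,h_{i+1},\ldots,h_n)\big)\qquad(0\le m\le h_i),
$$
and put $F^m=0$ for $m>h_i$. This is a quasi-valuation. It comes from a filtration of $\pi_{i*}\cG(h_i)$ with successive quotients $\cM^{\lambda,i}_{(a,h_i-m)}$. By Corollary \ref{Cor:vanishing}(2), the associated graded algebra is $A^{(i)}$.
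\end{proof}

\subsection{Vanishing at roots of unity}
Let $f_i=1-z_i^k$, and write $f^m=\prod_if_i^{m_i}$ for $m\in\NN^n$. On the summands of $A$ define
$$
F^wW_h^\lambda=\sum_{m\in\NN^n,\ km\le h,\ m\succeq w}f^m\,W^\lambda_{h-km}.
$$
This is a quasi-valuation on $A$. Let $G$ be its associated graded algebra.

To compute $G$, let $B_r^\lambda$ be the sum of those $M^\lambda_a$, $a\in\NN^n$, for which $r_i-k<a_i\le r_i$ for all $i$. The space $W_h^\lambda$ is the direct sum of the blocks $B^\lambda_{h-km}$ with $0\le km\le h$. Multiplication by $f^m$ changes a homogeneous element only by terms of higher degree. By unitriangularity,
$$
W^\lambda_h=\bigoplus_{0\le km\le h}f^mB^\lambda_{h-km},\qquad
f^mW^\lambda_{h-km}=\bigoplus_{m'\ge m,\ km'\le h}f^{m'}B^\lambda_{h-km'}.
$$
Hence $G_d$ has one piece for each $(h,\alpha,m)$ with $(h,\alpha)\in\Gamma_d$ and $0\le km\le h$. With $\lambda=\lambda(h,\alpha)$ and $r=h-km$, this piece is
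\begin{equation}\label{Eq:piece}
W_r^\lambda\Big/\sum_{i:\ r_i\ge k}f_iW^\lambda_{r-k\mathbf e_i}\ \cong\ B_r^\lambda.
\end{equation}
The multiplication of the quotients on the left is induced by that of the algebras $M^\lambda$.

We index these pieces by $u=(c,b,\beta)\in\NN^{3n}$, where
$$
c_i=d-m_i,\qquad b_i=kd-h_i,\qquad\beta_i=\alpha_i+\cdots+\alpha_n\qquad(1\le i\le n).
$$
The conditions on $(h,\alpha,m)$ become
$$
c_i\le d,\qquad b_i\le kc_i,\qquad\beta_1\le(N-n^2k)d+n|b|,\qquad\beta_{i+1}\le\beta_i.
$$
They define sets $P_d$ of the kind considered in Section \ref{Sec:chains}, and $G_d=\bigoplus_{u\in P_d}G_{d,u}$. In these coordinates,
\begin{equation}\label{Eq:dictionary}
r=kc-b,\qquad J=\supp b,\qquad p=\max(\supp\beta\cup\{0\}).
\end{equation}

\begin{proposition}\label{Prop:third}
The algebra $G$ satisfies {\rm(L1)}, {\rm(L2)} and {\rm(L3)}.
\end{proposition}

\begin{proof}
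(L1) A block has at most $k^n$ summands. Their dimensions are bounded by Proposition \ref{Prop:M}(2).

(L2) Fix $(d,u)$, let $\lambda=(J,p)$ and $r$ be given by \eqref{Eq:dictionary}, and put $S=\supp r$. The ring
$$
E=H^0(Z_{\lambda,S},\cO)\otimes K[z_i\mid i\in S]/(f_i\mid i\in S)
$$
is reduced, by Lemma \ref{Lem:strata} and because $k$ is invertible in $K$. By Proposition \ref{Prop:M}(3), restriction to $Z_{\lambda,S}$ defines a ring homomorphism
$$
\bigoplus_{\supp a\subset S}M_a^\lambda\longrightarrow E.
$$
By \eqref{Eq:piece} it induces maps $\varepsilon_e:G_{ed,eu}\to E$ for $e\geq1$, with $\varepsilon_e(g^e)=\varepsilon_1(g)^e$. It suffices to show that $\varepsilon_1$ is injective on $B_r^\lambda$.

The degrees $a$ occurring in $B_r^\lambda$ are distinct modulo $k$, so we can treat each $M_a^\lambda$ separately. If $i\in S\setminus J$, then $r_i=kc_i\ge k$, and hence $a_i\ge1$. Thus $S\setminus\supp a\subset J$. By Lemma \ref{Lem:strata}, the scheme $Z_{\lambda,\supp a}$ is the product of $Z_{\lambda,S}$ with projective lines. Restriction of global functions to $Z_{\lambda,S}$ is therefore injective, as required.

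(L3) Let $v\in P_1$ with $v\le u$, and let $r'$ be attached to $v$ by \eqref{Eq:dictionary}. Then $u+v$ has the same type $\lambda$ as $u$. If $i\notin J$ and $r_i'>0$, then $c_i(u)\ge c_i(v)\ge1$, so $r_i\ge k\ge\kappa$.

Let $0\le a\le r+r'$, and put $\bar a=\min(a,r)$ componentwise. Whenever $\bar a_i<a_i$, we have $r_i'>0$, so either $i\in J$ or $\bar a_i=r_i\ge\kappa$. Proposition \ref{Prop:M}(2) gives
$$
M_a^\lambda=z^{a-\bar a}M^\lambda_{\bar a}.
$$
Since $a-\bar a\le r'$, the monomial $z^{a-\bar a}$ represents an element of $G_{1,v}$. The elements of $M_{\bar a}^\lambda$ represent elements of $G_{d,u}$. As the spaces $M^\lambda_a$ span $W^\lambda_{r+r'}$, condition (L3) follows.
\end{proof}

\section{Applications to projective varieties}\label{Sec:appl}

\begin{theorem}\label{Thm:main}
Let $X\subset\PP(V)$ be a non-empty reduced closed subscheme over an algebraically closed field. There is an integer $N_0$ with the following property. For $N\ge N_0$, let $X_N$ be the image of $X$ under the complete linear system $|\cO_X(N)|$. Then a finite sequence of linear changes of coordinates and passages to initial ideals, with respect to weight vectors, transforms the ideal of $X_N$ into the radical ideal of an arrangement.
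\end{theorem}

\begin{proof}
If $\dim X=0$, there is nothing to prove. Otherwise take $N_0=n^2k$, with $k$ as in Section \ref{Sec:three}. Propositions \ref{Prop:first}, \ref{Prop:second} and \ref{Prop:third}, together with Corollary \ref{Cor:criterion}, give
$$
R\rightsquigarrow A^{(0)}\rightsquigarrow\cdots\rightsquigarrow A^{(n)}\rightsquigarrow G\rightsquigarrow D,
$$
where $D$ is the homogeneous coordinate ring of an arrangement. Apply Lemma \ref{Lem:groebner} from right to left. All these algebras are generated in degree one, and each arrow is the passage to an initial ideal. In particular, $R$ is the homogeneous coordinate ring of $X_N$.
\end{proof}

\begin{corollary}\label{Cor:family}
For $N\ge N_0$ there is a flat family of subschemes of $\PP(H^0(X,\cO_X(N))^*)$ over a smooth pointed curve such that:
\begin{enumerate}
\item the special fibre is an arrangement with the same Hilbert function as $X_N$;
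\item every other closed fibre is projectively equivalent to $X_N$.
\end{enumerate}
\end{corollary}

\begin{proof}
An initial ideal defines the limit in the Hilbert scheme under a one-parameter subgroup. The closure of the orbit of $X_N$ under the projective linear group is invariant, so it contains all the successive limits in Theorem \ref{Thm:main}. Choose a map from a smooth pointed curve to this closure, sending the marked point to the arrangement and all other points into the orbit. Then pull back the universal family.
\end{proof}

In particular, every smooth projective variety is an embedded smoothing of an arrangement, and every projective surface without nilpotents degenerates to a reduced union of planes.

\begin{example}\label{Ex:curve}
Let $X$ be an integral curve of degree $\delta$, and let $N=k+\rho$. The pencil has no base points, so only pieces with $b=0$ are non-zero. The pieces with $\beta=0$ define a cone over $k\delta$ points. Those with $\beta>0$ are non-zero only for $c=0$, and then have dimension $\delta$. The limit consists of $k\delta$ concurrent lines, together with $\delta$ chains of $\rho$ lines starting at their common point.
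\end{example}

\section{Remarks and outlooks}\label{Sec:outlook}

\subsection{}
Reducedness of the geometric fibres is an open condition in proper flat families. The hypothesis on $X$ in Corollary \ref{Cor:family} is therefore necessary.

\subsection{}
We do not control the singularities of the arrangement. Already in Example \ref{Ex:curve}, many lines pass through one point. This, together with the re-embedding, is why Theorem \ref{Thm:main} is consistent with the obstructions in \cite{H97,CCFM,CDV}.

\subsection{}
The constant $N_0$ comes from Serre vanishing, and it would be useful to bound it in terms of the regularity of $X$. Our proof also changes coordinates between its Gr\"obner degenerations. We do not know whether a single one-parameter subgroup always suffices.

\subsection{}
Given finitely many reduced closed subschemes of $X$, can the degeneration be chosen so that each of them tends to an arrangement as well? The construction above does not give this, because the direct images used to define $M^\lambda$ do not preserve surjections.

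\begin{thebibliography}{99}

\bibitem{CCFM} A.~Calabri, C.~Ciliberto, F.~Flamini and R.~Miranda, \emph{On the $K^2$ of degenerations of surfaces and the multiple point formula}, Ann. of Math. (2) \textbf{165} (2007), 335--395.

\bibitem{CFL} R.~Chiriv\`i, X.~Fang and P.~Littelmann, \emph{Seshadri stratifications and standard monomial theory}, Invent. Math. \textbf{234} (2023), 489--572.

\bibitem{CDV} A.~Constantinescu, E.~De Negri and M.~Varbaro, \emph{Singularities and radical initial ideals}, Bull. Lond. Math. Soc. \textbf{52} (2020), 674--686.

\bibitem{DHZ} D.~Dais, C.~Haase and G.~M.~Ziegler, \emph{All toric local complete intersection singularities admit projective crepant resolutions}, Tohoku Math. J. (2) \textbf{53} (2001), 95--107.

\bibitem{DEP} C.~De Concini, D.~Eisenbud and C.~Procesi, \emph{Hodge algebras}, Ast\'erisque \textbf{91} (1982).

\bibitem{FOV} H.~Flenner, L.~O'Carroll and W.~Vogel, \emph{Joins and intersections}, Springer Monographs in Mathematics, Springer, 1999.

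\bibitem{GP} M.~Gross and S.~Popescu, \emph{Equations of $(1,d)$-polarized abelian surfaces}, Math. Ann. \textbf{310} (1998), 333--377.

\bibitem{HPPS} C.~Haase, A.~Paffenholz, L.~Piechnik and F.~Santos, \emph{Existence of unimodular triangulations: positive results}, Mem. Amer. Math. Soc. \textbf{270} (2021), no.~1321.

\bibitem{H66} R.~Hartshorne, \emph{Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES \textbf{29} (1966), 5--48.

\bibitem{H97} R.~Hartshorne, \emph{Families of curves in $\PP^3$ and Zeuthen's problem}, Mem. Amer. Math. Soc. \textbf{130} (1997), no.~617.

\bibitem{Ho} W.~V.~D.~Hodge, \emph{Some enumerative results in the theory of forms}, Proc. Cambridge Philos. Soc. \textbf{39} (1943), 22--30.

\bibitem{KM} K.~Kaveh and C.~Manon, \emph{Khovanskii bases, higher rank valuations, and tropical geometry}, SIAM J. Appl. Algebra Geom. \textbf{3} (2019), 292--336.

\bibitem{Kn} A.~Knutson, \emph{Balanced normal cones and Fulton--MacPherson's intersection theory}, Pure Appl. Math. Q. \textbf{2} (2006), 1103--1130.

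\end{thebibliography}

\end{document}
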